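\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem~A}
\newtheorem*{theoremB}{Theorem~B}
\newtheorem*{corC}{Corollary~C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\smin}{s_{\min}}
\newcommand{\free}{{\rm free}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\w}{\widetilde}

\title{Outliers and strong convergence of sparse Wigner matrices}
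\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W_1,\dots,W_r$ be independent $n\times n$ sparse Wigner matrices with bounded weights, where $W_j$ has about $b_j\log n$ non-zero entries in a row. We find the limit of the spectrum, outliers included, of every self-adjoint non-commutative polynomial in these matrices. The limit is described by an explicit compact family of finite rank deformations of a free semicircular system. We also obtain two sharp thresholds. For the centered and normalized adjacency matrices of independent Erd\H os--R\'enyi graphs $\mathcal G(n,p)$ with $np\to\infty$ and $p\to0$, they read as follows.
\begin{itemize}
\item The matrices converge strongly to a free semicircular system if and only if $\liminf\frac{np}{\log n}\ge\frac1{\log(4/e)}$.
\item They do so jointly with every strongly convergent family of deterministic matrices if and only if $\frac{np}{\log n}\to\infty$.
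\end{itemize}
Strong convergence was previously known for $np\gg\log^4n$. The results come from a single equation of BBP type, which locates and counts the outliers of $A+X$, where $X$ is a sparse random block matrix and $A$ is an arbitrary bounded deterministic matrix.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Since the work of Voiculescu \cite{Vo}, it is known that independent Wigner matrices behave in the large $n$ limit like a free semicircular system $s=(s_1,\dots,s_r)$: the empirical spectral distribution of a self-adjoint polynomial $F$ in the matrices converges to the distribution of $F(s)$. Such a statement does not see individual eigenvalues. Haagerup and Thorbj\o rnsen \cite{HT} proved that for GUE matrices no polynomial has \emph{outliers}, that is, eigenvalues which stay away from the spectrum of $F(s)$.

This property is called strong convergence. A tuple $Y^{(n)}$ of self-adjoint random matrices \emph{converges strongly} to a tuple $y$ in a $C^*$-algebra with a faithful trace $\tau$ if
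$$
\tr F(Y^{(n)})\to\tau(F(y))\quad\text{and}\quad\|F(Y^{(n)})\|\to\|F(y)\|
$$
in probability for every non-commutative polynomial $F$. Here and below $\tr$ is the normalized trace. Strong convergence holds for dense Wigner matrices \cite{Sc,An}, also jointly with deterministic matrices \cite{Ma,BC}, and for random permutations \cite{BoC}.

We study this property for sparse matrices. Fix bounded real random variables $\xi_1,\dots,\xi_r$ with $\E\xi_j^2=1$, and numbers $p_j=p_j(n)$ with $np_j\to\infty$ and $p_j\to0$. Let $W=(W_1,\dots,W_r)$ be independent $n\times n$ symmetric matrices with zero diagonal, where the entries of $W_j$ above the diagonal are independent copies of
$$
\frac{\chi_j\xi_j-p_j\,\E\xi_j}{\sqrt{np_j}},
$$
and $\chi_j$ is a Bernoulli variable with mean $p_j$, independent of $\xi_j$. The choice $\xi_j=1$ gives the centered adjacency matrix of $\mathcal G(n,p_j)$.

A single matrix of this kind is well understood. It has no outliers when $np\gg\log n$ \cite{BGBK}. Tikhomirov and Youssef \cite{TY} and Alt, Ducatez and Knowles \cite{ADK} showed that for $np\asymp\log n$ the outliers are produced by rows of squared norm $\alpha>2$, and are located at $\pm\alpha/\sqrt{\alpha-1}$. For Erd\H os--R\'enyi graphs this places the transition at $np=\log n/\log(4/e)$. Rectangular matrices at the same scale are treated in \cite{DWWZ}, and finite rank deformations for $np\gg\log n$ in \cite{DFW}.

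Much less is known about several matrices. The universality theory of Brailovskaya and van Handel \cite{BvH}, together with the work of Bandeira, Boedihardjo and van Handel \cite{BBvH}, gives strong convergence when $np_j\gg\log^4n$. To our knowledge, no result for general polynomials reaches the scale $\log n$. This leaves the following questions.
{\it
\begin{enumerate}
\item At which sparsity does strong convergence break down? Can a polynomial have outliers when none of the matrices $W_j$ does?
\item What replaces the semicircular system below that sparsity?
\item Is there one mechanism behind the outliers of all these models?
\end{enumerate}
}

We answer the three questions. To describe the limit, let $(e_u)$ be an orthonormal basis indexed by the finite words $u$ in the letters $1,\dots,r$. Put $l_je_u=e_{ju}$ and $s_j=l_j+l_j^*$. This is the Fock space realization of a free semicircular system, with $\tau=\langle e_\emptyset,\cdot\,e_\emptyset\rangle$. For $\alpha\in[0,\infty)^r$, let $s_j^\alpha$ be obtained from $s_j$ by multiplying the two entries which connect $e_\emptyset$ and $e_j$ by $\sqrt{\alpha_j}$. Finally, define
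$$
h_j(t):=\sup_{\lambda\in\R}\big(\lambda t+1-\E e^{\lambda\xi_j^2}\big).
$$
When $|\xi_j|=1$ we have $h_j(t)=t\log t-t+1$, so that $h_j(2)=\log(4/e)$.

\begin{theoremA}
Assume that $np_j/\log n\to b_j\in(0,\infty]$ for each $j$, and let
$$
\cA:=\Big\{\alpha\in[0,\infty)^r:\ \sum_{j=1}^rb_j\,h_j(\alpha_j)\le1\Big\},
$$
with the convention $\infty\cdot0=0$. Then for every self-adjoint polynomial $F$, the Hausdorff distance between
$$
\spec F(W)\quad\text{and}\quad\bigcup_{\alpha\in\cA}\spec F(s^\alpha)
$$
tends to zero in probability. In particular, for every polynomial $F$, the norm $\|F(W)\|$ converges in probability to $\max_{\alpha\in\cA}\|F(s^\alpha)\|$.
\end{theoremA}

Thus each vertex $x$ contributes the spectrum of $F(s^\alpha)$, where $\alpha_j$ is the squared norm of the $x$-th row of $W_j$, and there are no other contributions. When all $\alpha_j$ are equal, the operators $s_j^\alpha$ are, up to scaling, the $t$-gaussians of Bo\.zejko and Wysocza\'nski \cite{BW}.

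Theorem~A follows from a result about a larger class of matrices, which addresses the third question. Fix $k\in\mathbb N$ and $L\ge2$. We view a $kn\times kn$ matrix $B$ as an $n\times n$ array of $k\times k$ blocks $B_{xy}$. A self-adjoint random matrix $X$ is called \emph{$L$-admissible} if $X_{xx}=0$, the blocks $X_{xy}$ with $x<y$ are independent and centered, and
$$
\|X_{xy}\|\le\frac L{\sqrt{\log n}}\ \text{ a.s.},\qquad\E\|X_{xy}\|^2\le\frac Ln.
$$
The blocks need not be identically or symmetrically distributed, and the entries within a block may be dependent. For a matrix $B$, let $Q_X(B)$ be the block diagonal matrix with
$$
Q_X(B)_{xx}:=\sum_yX_{xy}B_{yy}X_{yx}.
$$

Write the Gaussian matrix with the same covariance as $X$ as $\sum_ig_i\Gamma_i$, where the $g_i$ are independent standard Gaussians and the $\Gamma_i$ are self-adjoint. As in \cite{BBvH}, put $X_\free:=\sum_i\Gamma_i\otimes s_i$, with free semicircular $s_i$. For a deterministic self-adjoint $A$, the bulk of the spectrum of $A+X$ is modeled by $\Sigma:=\spec(A\otimes1+X_\free)$. For $z\notin\Sigma$ set
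$$
M(z):=(\id\otimes\tau)\big((z-A\otimes1-X_\free)^{-1}\big).
$$This matrix solves the Dyson equation $M^{-1}=z-A-\E[XMX]$.

\begin{theoremB}
There is $C=C(k,L)$ with the following property. For each $n$, let $X$ be $L$-admissible, and let $A$ be a deterministic self-adjoint matrix with $\|A\|\le L$. Put
$$
H:=A+X,\qquad H^\sharp(z):=A+Q_X(M(z)).
$$
Fix $\varepsilon>0$. Then with probability tending to one, for all $z\in[-L,L]$ with $\dist(z,\Sigma)\ge1/L$, we have
\begin{align*}
\dist(z,\spec H)&\le C\dist(z,\spec H^\sharp(z))+\varepsilon,\\
\dist(z,\spec H^\sharp(z))&\le C\dist(z,\spec H)+\varepsilon,
\end{align*}
and, whenever $\dist(z,\spec H^\sharp(z))\ge\varepsilon$, the matrices $H$ and $H^\sharp(z)$ have the same number of eigenvalues greater than $z$.
\end{theoremB}

Informally, the outliers of $A+X$ are the solutions of
\begin{equation}\label{eq:outlier}
\det\Big(z-A-Q_X(M(z))\Big)=0.
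\end{equation}
Let us make a few remarks. For $k=1$, $A=0$ and $X=W_1$, equation \eqref{eq:outlier} becomes $z=\alpha m_{sc}(z)$, where $\alpha$ is a squared row norm and $m_{sc}(z)=\tau((z-s_1)^{-1})$. Its solutions are the points $\pm\alpha/\sqrt{\alpha-1}$, $\alpha>2$, found in \cite{TY,ADK}.

In general, put $\Delta(z):=Q_X(M(z))-\E Q_X(M(z))$. Up to a negligible error, \eqref{eq:outlier} reads $\det(1-M(z)\Delta(z))=0$. This is the equation which governs the BBP transition for low rank deformations \cite{BBP,BGN}, with $\Delta(z)$ in the role of the deformation. Tikhomirov and Youssef described such an analogy heuristically in \cite{TY} and raised the problem of developing it. Theorem~B makes it exact, even when the number of outliers is a power of $n$.

We now return to the first question.

\begin{corC}[Thresholds for strong convergence]\leavevmode
\begin{itemize}
\item[(a)] The tuple $W$ converges strongly to $s$ if and only if
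$$
\liminf_{n\to\infty}\frac{np_j}{\log n}\ge\frac1{h_j(2)}\quad\text{for every }j.
$$
\item[(b)] The following two conditions are equivalent.
\begin{itemize}
\item[(i)] For every tuple $D$ of deterministic self-adjoint $n\times n$ matrices converging strongly to some $\mathbf d$, the tuple $(W,D)$ converges strongly to $(s,\mathbf d)$, with $s$ free from $\mathbf d$.
\item[(ii)] $np_j/\log n\to\infty$ for every $j$.
\end{itemize}
\end{itemize}
\end{corC}

The number $1/h_j(2)$ is the outlier threshold of the single matrix $W_j$. Part (a) therefore says that \emph{if none of the matrices has outliers, then no polynomial in them has outliers}. At the threshold the row norms do not concentrate, so the tuples $s^\alpha$ with $\alpha\in\cA$ differ substantially from $s$. They create no new spectrum because $\sum_j(\alpha_j-1)^2\le1$. For equal $\alpha_j$, this is the range in which Ricard \cite{Ri} proved that $t$-gaussians generate the same von Neumann algebra as a free semicircular system.

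All our statements concern convergence in probability at first order. We do not treat fluctuations of the outliers, or variance profiles with entries much larger than $1/n$.

\section{Overview of the proof}

The proofs in \cite{TY,ADK} rest on counting paths of logarithmic length in a random graph. A general deterministic matrix connects all pairs of vertices, so we argue differently. The central object is the \emph{compensated matrix}
$$
K:=M^{-1}-X+Q_X(M).
$$
For scalar $M$ this is, up to small terms, the matrix in the Ihara--Bass formula, which is used for related purposes in \cite{BGBK,ADK,BoC}. To second order, inserting the block $X_{xy}$ changes the Schur complement at $x$ by $-X_{xy}M_{yy}X_{yx}$. The term $Q_X(M)$ cancels this change at every vertex, however large its degree. One therefore expects $K^{-1}$ to be bounded even when $A+X$ has many outliers. For $M=M(z)$ we have $z-A-X\approx K-\Delta(z)$, so Theorem~B becomes a statement about a low rank perturbation of $K$.

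\medskip

{\bf Thin subspaces.} We call a subspace \emph{thin} if its dimension is $O(n/\log^{10}n)$. The compression of $X$ to a deterministic thin subspace has a small norm. By decoupling, the same holds for every non-constant term in the formal expansion of $K^{-1}$ in powers of $X$. It also holds on the span of the vertices where $\Delta$ is large, although this subspace depends on $X$.

\medskip

{\bf Bounding $K^{-1}$.} Known estimates for moments of the resolvent lose powers of $\log n$ when they are used to exclude outliers. They lose nothing if one only asks that the outliers span a thin subspace. We use them in this weaker form, and add the entries of $X$ in a bounded number of batches, each of small norm.

At each step, the small eigenvalues of the current matrix span a thin subspace which is independent of the next batch. On this subspace, the effect of the batch is cancelled by its compensation. The other eigenvalues are too far from zero to reach it in one step. So the inverse grows by at most a constant factor in each step. Gradual addition of randomness is a familiar device in the study of resolvents; for sparse graphs see, for example, \cite{HK}.

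\medskip

{\bf Polynomials.} The linearization trick of \cite{HT,An} reduces Theorem~A to linear polynomials with matrix coefficients. For these, \eqref{eq:outlier} splits into $n$ equations of size $k$, one for each vertex. Each of them is the Schur complement equation for a tuple $s^\alpha$ at the vector $e_\emptyset$.

\section{Preliminaries}

Throughout, $k$ and $L$ are fixed, $n\to\infty$, and $R:=L/\sqrt{\log n}$. ``Admissible'' means $L$-admissible. The letters $C,c$ denote positive constants which depend only on $k$, $L$ and on other parameters declared fixed. We write $\smin(T)$ for the smallest singular value, ``w.h.p.'' for ``with probability tending to one'', and $Y\approx Y'$ if $\|Y-Y'\|\to0$ in probability. A projection is thin if its range is thin.

Every statement below is proved for an arbitrary sequence of data. The convergence is therefore uniform over all data satisfying the hypotheses with given constants. This allows us to apply the statements conditionally.

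Let $X$ be admissible. For a pair $e=\{x,y\}$, let $Z_e$ be the matrix which keeps only the blocks $X_{xy}$ and $X_{yx}$, so that $X=\sum_eZ_e$. For deterministic $B$, put
$$
\cS(B):=\E Q_X(B),\qquad\eta(B):=\E[XBX]=\sum_e\E[Z_eBZ_e].
$$
The matrix $\sum_eZ_e^2=Q_X(1)$ is the block diagonal part of $X^2$. Hence
\begin{equation}\label{eq:Qbound}
\|Q_X(B)\|\le\|B\|\|X\|^2,\qquad\sum_y\|X_{xy}\|^2\le k\|X\|^2.
\end{equation}
The off-diagonal blocks of $\sum_eZ_eBZ_e$ are $X_{xy}B_{yx}X_{xy}$. The Schur test and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:off}
\Big\|\sum_eZ_eBZ_e-Q_X(B)\Big\|\le kR\|X\|\|B\|,\qquad\|\eta(B)-\cS(B)\|\le\frac{C\|B\|}{\sqrt n}.
\end{equation}
By the Cauchy--Schwarz inequality again,
\begin{equation}\label{eq:diag}
\|Q_X(B)\|\le\sqrt k\,R\|X\|\Big(\sum_y\|B_{yy}\|^2\Big)^{1/2}.
\end{equation}
Finally, for deterministic vectors $u,v$, independence gives
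\begin{equation}\label{eq:var}
\E|\langle u,Xv\rangle|^2\le\frac{2L}n\|u\|^2\|v\|^2.
\end{equation}

\subsection{Norms and row sums}

We use the following consequence of \cite[Theorem~2.7]{BGBK}. Let $Y$ be an $N\times N$ symmetric matrix with independent centered entries on and above the diagonal. Assume that $\E Y_{ij}^2\le1/N$ and $|Y_{ij}|\le1/q$, where $1\le q\le N^{1/10}$. Then
\begin{equation}\label{eq:BGBK}
\E\|Y\|\le C\Big(1+\frac{\zeta}{\sqrt{\max(1,\log\zeta)}}\Big),\qquad\zeta:=\frac{\sqrt{\log N}}q.
\end{equation}

\begin{lemma}\label{l:norm}
There is $C=C(k,L)$ with the following property. Fix $\theta\in(0,1]$, and let $X$ be admissible and supported on $S\times S$, where $S\subset[n]$ is deterministic and $|S|\le\theta n$. Then $\|X\|\le C/\sqrt{\log(2/\theta)}$ w.h.p. For each fixed $q$, the same bound holds for $\limsup_n(\E\|X\|^q)^{1/q}$.
\end{lemma}

\begin{proof}
Enlarge $S$ to size $\lceil\theta n\rceil$. Split $X$ according to the position within a block, the upper or lower triangular part, and the real or imaginary part. This gives $4k^2$ real matrices, each with independent centered entries. Let $Y$ be the symmetric dilation of one of them, of size $N=2\lceil\theta n\rceil$, and put $\sigma^2:=NL/n$.

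We apply \eqref{eq:BGBK} to $Y/\sigma$ with $q=\sigma/R$. Then $\zeta=(1+o(1))L/\sigma$ and $\sigma^2=(2+o(1))\theta L$, so $\E\|Y\|\le C/\sqrt{\log(2/\theta)}$ for large $n$. The norm is a convex Lipschitz function of independent entries bounded by $R\to0$. By Talagrand's inequality \cite{BLM}, $\|Y\|-\E\|Y\|\to0$ in every $L^q$.
\end{proof}

In particular, the norms of admissible matrices have bounded moments of all orders. We use this without further mention.

Next, let $Y_1,\dots,Y_n$ be independent variables with values in $[0,L'/\log n]$ and $\sum_y\E Y_y\le\mu$. Chernoff's inequality gives
\begin{equation}\label{eq:chernoff}
\Prob\Big\{\sum_yY_y\ge\delta\Big\}\le\Big(\frac{e\mu}\delta\Big)^{\delta\log n/L'}.
\end{equation}
This is at most $n^{-2}$ once $\mu$ is small enough in terms of $\delta$ and $L'$.

Given a deterministic $M$ and $\delta>0$, we put $\Delta:=Q_X(M)-\cS(M)$ and define the set of \emph{heavy} vertices
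$$
\cH_\delta:=\{x\in[n]:\ \|\Delta_{xx}\|>\delta\}.
$$
For $S\subset[n]$, we denote by $P_S$ the projection onto the corresponding blocks.

\begin{lemma}\label{l:rows}
Let $X$ be admissible, and let $M,B$ be deterministic matrices of norm at most $L$.
\begin{itemize}
\item[(a)] If $\frac1n\sum_y\|B_{yy}\|\to0$, then $Q_X(B)\approx0$.
\item[(b)] For fixed $\delta>0$, we have $|\cH_\delta|\le n^{1-c}$ w.h.p.
\item[(c)] If the blocks of $X$ are bounded by $o(1/\sqrt{\log n})$, then $\Delta\approx0$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply \eqref{eq:chernoff} to the variables $\|X_{xy}\|^2\|B_{yy}\|$, and take a union bound over $x$.

Suppose that the blocks of $X$ are bounded by $R'$. Each entry of $\Delta_{xx}$ is a sum of independent centered terms bounded by $CR'^2$, with total variance at most $CR'^2$. Bernstein's inequality gives $\Prob\{x\in\cH_\delta\}\le C\exp(-c/R'^2)$. Now (b) follows from Markov's inequality, and (c) from a union bound.
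\end{proof}

\subsection{Perturbations supported on a subspace}

The next lemma is a quantitative form of the Birman--Schwinger principle.

\begin{lemma}\label{l:BS}
Let $T,T'$ be invertible self-adjoint matrices, let $P$ be an orthogonal projection, and let $\Theta=P\Theta P$. Assume that $T^{\pm1}$, $T'^{\pm1}$ and $\Theta$ have norms at most $g$, and put $\epsilon:=\|P(T^{-1}-T'^{-1})P\|$. Then, with constants depending only on $g$,
$$
\smin(T-\Theta)\ge c\,\smin(T'-\Theta)-C\epsilon.
$$
If, in addition, $\smin(T'-\Theta)\ge1/g$ and $\epsilon$ is small enough in terms of $g$, then
$$
\big\|P\big((T-\Theta)^{-1}-(T'-\Theta)^{-1}\big)P\big\|\le C\epsilon.
$$
\end{lemma}

\begin{proof}
Put $P^\perp:=1-P$. Since $P^\perp\Theta=0$, we have
$$
T-\Theta=(1-\Theta T^{-1}P^\perp)\,(1-\Theta PT^{-1}P)\,T,
$$
and the first factor has inverse $1+\Theta T^{-1}P^\perp$. Hence $\smin(T-\Theta)$ is comparable to $\smin(1-\Theta PT^{-1}P)$. When these numbers are positive,
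$$
P(T-\Theta)^{-1}P=PT^{-1}P\,(1-\Theta PT^{-1}P)^{-1}.
$$
Both expressions involve $T$ only through $PT^{-1}P$. The lemma follows by comparing them with the same expressions for $T'$.
\end{proof}

\subsection{The free model}

We will need the comparison of resolvent moments obtained by combining \cite[Theorem~6.8]{BvH} with \cite[Theorem~6.1]{BBvH}. We state it in a slightly weakened form.

\begin{theorem}[\cite{BvH,BBvH}]\label{th:moments}
Let $T$ be a deterministic self-adjoint matrix, and let $X$ be a sum of independent centered self-adjoint matrices of norm at most $R$. Put $\sigma^2:=\|\E X^2\|$, and let $v^2$ be the norm of the covariance matrix of the entries of $X$. Then for $p\in\mathbb N$ and $\operatorname{Im}z>0$, the numbers
$$
\big(\E\tr|z-T+X|^{-2p}\big)^{1/2p}\quad\text{and}\quad\big((\tr\otimes\tau)|z-T\otimes1+X_\free|^{-2p}\big)^{1/2p}
$$
differ by at most
$$
Cp^3\Big(\frac{R\sigma^2+R^3}{(\operatorname{Im}z)^4}+\frac{v^2\sigma^2}{(\operatorname{Im}z)^5}\Big),
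$$
where $C$ is a universal constant.
\end{theorem}

For admissible $X$ we have $\sigma^2\le L$ and $v^2\le C/n$.

We say that a deterministic self-adjoint matrix $M$ is \emph{$L$-stable} for $X$ if $\|M\|,\|M^{-1}\|\le L$, and there is a matrix $B$ such that
\begin{equation}\label{eq:stable}
1\le B\le L,\qquad\eta(MBM)\le(1-1/L)B.
\end{equation}
This property is preserved if we delete a deterministic set of the summands $Z_e$, or multiply $X$ by $t\in[0,1]$. Stable matrices are supplied by the following standard lemma.

\begin{lemma}\label{l:dyson}
Let $\cX$ be a semicircular element over a unital $C^*$-algebra $\mathcal B$, with conditional expectation $\mathbf E$ and covariance $\eta$. Let $T\in\mathcal B$ be self-adjoint, and assume that $T-\cX$ is invertible. Then $M:=\mathbf E(T-\cX)^{-1}$ and $B:=1+\eta\big(\mathbf E(T-\cX)^{-2}\big)$ satisfy
$$
M^{-1}=T-\eta(M),\qquad B\ge1,\qquad\eta(MBM)=B-1.
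$$
\end{lemma}

\begin{proof}
The function $M(u):=\mathbf E(T+u-\cX)^{-1}$ satisfies $(T+u-\eta(M(u)))M(u)=1$ for large $u$; see \cite{Le,HT,MS}. By analytic continuation, the identity holds near $u=0$. Differentiating it at zero, we see that $N:=\mathbf E(T-\cX)^{-2}=-M'(0)$ satisfies $N=M(1+\eta(N))M$. It remains to apply $\eta$ to both sides.
\end{proof}

\section{Compressions to thin subspaces}

In this section, $X$ is admissible, $M$ is a deterministic matrix with $\|M\|\le L$, and $Q:=Q_X(M)$.

\begin{lemma}\label{l:thin}
If $P$ is a deterministic thin projection, then $\E\|PXP\|\to0$.
\end{lemma}

\begin{proof}
Let $S:=\{x:\ \|P_{xx}\|\ge\log^{-4}n\}$, so that $|S|=O(n/\log^6n)$. Lemma~\ref{l:norm} applies to $P_SXP_S$ with every fixed $\theta$. Hence $\E\|P_SXP_S\|\to0$.

If $e=\{x,y\}$ is not contained in $S$, then
$$
\|PZ_eP\|\le2R\,\|P_{xx}\|^{1/2}\|P_{yy}\|^{1/2}\le2R\log^{-2}n.
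$$
Further, $Z_ePZ_e$ is a positive matrix supported on two vertices, so it is at most twice its block diagonal part. Therefore
$$
\Big\|\sum_e\E(PZ_eP)^2\Big\|\le2\|\cS(P)\|\le\frac{2L}n\operatorname{rank}P=O(\log^{-10}n).
$$
The matrix Bernstein inequality \cite{Tr} now gives
$$
\E\Big\|\sum_{e\not\subset S}PZ_eP\Big\|=O(\log^{-9/2}n)+O(R/\log n).
$$
The result follows.
\end{proof}

Let $V_\ell$ be the Taylor coefficients at $t=0$ of $(1-tMX+t^2MQ)^{-1}M$. Thus
\begin{equation}\label{eq:rec}
V_0=M,\qquad V_1=MXM,\qquad V_\ell=MXV_{\ell-1}-MQV_{\ell-2}.
\end{equation}
We compare them with $U_0:=M$ and
$$
U_\ell:=\sum_{e_1,\dots,e_\ell\text{ distinct}}MZ_{e_1}MZ_{e_2}\cdots MZ_{e_\ell}M.
$$

Sums over distinct indices can be decoupled by the classical random partition argument; see \cite{dlPG}. Fix $m\in\mathbb N$ and $0<\theta\le1/m$. Independently of $X$, give the pairs $e$ independent labels, equal to each of $1,\dots,m$ with probability $\theta$, and to $0$ otherwise. Let $I_i$ be the set of pairs with label $i$. Then for any function $f$,
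\begin{equation}\label{eq:decouple}
\sum_{e_1,\dots,e_m\text{ distinct}}f(e_1,\dots,e_m)=\theta^{-m}\,\E_{\rm labels}\sum_{e_1\in I_1,\dots,e_m\in I_m}f(e_1,\dots,e_m).
\end{equation}
Given the labels, the matrices $X_{[i]}:=\sum_{e\in I_i}Z_e$ are independent and admissible.

\begin{lemma}\label{l:NB}
For each fixed $\ell$, we have $V_\ell\approx U_\ell$.
\end{lemma}

\begin{proof}
There is nothing to prove for $\ell\le1$. Let $\ell\ge2$ and $\w Q:=\sum_eZ_eMZ_e$. By \eqref{eq:off}, we have $\w Q\approx Q$. In view of \eqref{eq:rec} and induction on $\ell$, it suffices to show that
$$
MXU_{\ell-1}-U_\ell-M\w QU_{\ell-2}\approx0.
$$
We separate the terms in which the new index coincides with an old one. This gives
$$
MXU_{\ell-1}=U_\ell+\sum_{j=1}^{\ell-1}T_j,\qquad M\w QU_{\ell-2}=T_1+\sum_{j=2}^{\ell-1}T_j',
$$
where, with all sums taken over distinct indices,
\begin{align*}
T_j&:=\sum_{e_1,\dots,e_{\ell-1}}MZ_{e_j}\cdot MZ_{e_1}\cdots MZ_{e_{\ell-1}}M,\\
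T_j'&:=\sum_{e_2,\dots,e_{\ell-1}}MZ_{e_j}MZ_{e_j}\cdot MZ_{e_2}\cdots MZ_{e_{\ell-1}}M.
\end{align*}
We will check that $\E\|T_j\|+\E\|T_j'\|\le CR$ for $j\ge2$.

Apply \eqref{eq:decouple} to $T_j$, and condition on the labels. We obtain a product of $M$'s, of the matrices $X_{[i]}$ with $i>j$, and of the factor
$$
\sum_{e\in I_j}Z_eBZ_e,\qquad B:=MX_{[1]}\cdots MX_{[j-1]}M.
$$
Condition further on $X_{[1]},\dots,X_{[j-2]}$, and apply \eqref{eq:var} to $X_{[j-1]}$. This shows that $\E\sum_y\|B_{yy}\|^2\le C$. By \eqref{eq:off}, \eqref{eq:diag} and independence, the product has expected norm at most $CR$.

For $T_j'$, the same procedure produces a factor $\sum_{e\in I_j}Z_e(MZ_eB)Z_e$, where $B$ is a product of $M$'s and $X_{[i]}$'s. Its norm is at most
$$
\Big\|\sum_eZ_e^2\Big\|\,\max_e\|MZ_eB\|\le LR\|X\|^2\|B\|.
$$
This completes the proof.
\end{proof}

\begin{prop}\label{p:iso}
Fix $\ell\ge1$ and $\delta>0$. Let $P$ be either a deterministic thin projection or the projection $P_{\cH_\delta}$. Then $PV_\ell P\approx0$.
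\end{prop}

\begin{proof}
By Lemma~\ref{l:NB} and \eqref{eq:decouple}, it suffices to find one fixed $\theta$ for which
\begin{equation}\label{eq:isogoal}
\E\|PMX_{[1]}BP\|\to0,\qquad B:=MX_{[2]}\cdots MX_{[\ell]}M.
\end{equation}
Here the expectation is over both $X$ and the labels.

Suppose first that $P$ is deterministic, or more generally that it is thin and depends only on the labels and on $X_{[0]}$. Condition on the labels and on all $X_{[i]}$ with $i\ne1$. The ranges of $M^*P$ and $BP$ span a thin subspace, which is now deterministic. If $P'$ is the projection onto it, then
$$
\|PMX_{[1]}BP\|\le L\|B\|\,\|P'X_{[1]}P'\|.
$$
Thus \eqref{eq:isogoal} follows from Lemma~\ref{l:thin}.

Now let $P=P_{\cH_\delta}$, and put $X':=X-X_{[0]}$. Under the joint law of $X$ and the labels, the blocks of $X'$ are independent, and $\sum_y\E\|X'_{xy}\|^2\le\ell\theta L$. By \eqref{eq:chernoff}, we can fix $\theta$ so small that $\|Q_{X'}(M)\|\le\delta/4$ w.h.p. Define
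$$
\cH':=\big\{x:\ \|(Q_{X_{[0]}}(M)-\cS(M))_{xx}\|>\delta/2\big\}.
$$
Since $Q_X=Q_{X_{[0]}}+Q_{X'}$, we have $\cH_\delta\subset\cH'\subset\cH_{\delta/4}$ w.h.p. By Lemma~\ref{l:rows}(b), we also have $|\cH'|\le n^{1-c}$ w.h.p.

On the event that both properties hold, we may replace $P$ by $P_{\cH'}$, to which the previous case applies. The complementary event contributes $o(1)$ to \eqref{eq:isogoal}, by the Cauchy--Schwarz inequality.
\end{proof}

\section{Invertibility of the compensated matrix}

For an invertible self-adjoint $M$, we write
$$
K(X,M):=M^{-1}-X+Q_X(M).
$$
The goal of this section is to bound the inverse of this matrix when $M$ is stable. We begin with two partial results. The first one has no restriction on the norm of $X$, but allows a thin set of small eigenvalues.

\begin{lemma}\label{l:bulk}
There is $w=w(k,L)\in(0,1]$ with the following property. If $X$ is admissible and $M$ is $L$-stable for $X$, then w.h.p. the matrix $K(X,M)$ has at most $n/\log^{10}n$ eigenvalues in $[-w,w]$.
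\end{lemma}

\begin{proof}
Put $T:=M^{-1}+\eta(M)$. On the Fock space, we have $X_\free=\Lambda+\Lambda^*$, where $\Lambda:=\sum_i\Gamma_i\otimes l_i$. We identify a matrix $B$ with $B\otimes1$. Then $\Lambda^*B\Lambda=\eta(B)$, which gives the factorization (compare \cite{Le})
$$
T-X_\free=(1-M\Lambda)^*M^{-1}(1-M\Lambda).
$$
By \eqref{eq:stable}, we have $(M\Lambda)^*B(M\Lambda)\le(1-1/L)B$. Hence $\|(M\Lambda)^j\|^2\le L(1-1/L)^j$ for all $j$. Summing the Neumann series, we get $\|(T-X_\free)^{-1}\|\le4L^4$.

Let $\epsilon:=1/(32L^4)$ and $p:=\lceil(\log n)^{1/10}\rceil$. Since $p^3R\to0$, Theorem~\ref{th:moments} shows that for large $n$,
$$
\E\tr|{\rm i}\epsilon-T+X|^{-2p}\le(8L^4)^{2p}=(16\epsilon^2)^{-p}.
$$
Each eigenvalue of $T-X$ in $[-\epsilon,\epsilon]$ contributes at least $(2\epsilon^2)^{-p}/(kn)$ to the trace. So the expected number of such eigenvalues is at most $kn8^{-p}=o(n/\log^{10}n)$.

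Finally, $K(X,M)=T-X+\Delta+(\cS(M)-\eta(M))$. Apply \eqref{eq:off}, and Lemma~\ref{l:rows}(b) with $\delta=\epsilon/4$. We see that w.h.p. $K(X,M)-(T-X)$ is the sum of a matrix of norm at most $\epsilon/2$ and a matrix of rank at most $kn^{1-c}$. By the min-max principle for singular values, the lemma holds with $w=\epsilon/2$.
\end{proof}

The second result concerns matrices $X$ of small norm, and does not require stability.

\begin{lemma}\label{l:weak}
Let $X$ be admissible, and let $M$ be deterministic and self-adjoint with $\|M^{\pm1}\|\le L$. Assume that $\|M\|\|X\|\le1/8$ w.h.p. Then $\|K(X,M)^{-1}\|\le2\|M\|$ w.h.p., and
$$
P\big(K(X,M)^{-1}-M\big)P\approx0
$$
for every deterministic thin projection $P$.
\end{lemma}

\begin{proof}
Suppose that $\|M\|\|X\|\le1/8$. By \eqref{eq:Qbound}, we have $\|tMX-t^2MQ_X(M)\|\le1/2$ for all complex $t$ with $|t|\le2$. Hence $K(X,M)^{-1}=\sum_\ell V_\ell$ has norm at most $2\|M\|$, and Cauchy's estimate gives $\|V_\ell\|\le2^{1-\ell}\|M\|$. It remains to apply Proposition~\ref{p:iso} to each term.
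\end{proof}

The main statement of the section is the following.

\begin{prop}\label{p:K}
There is $g=g(k,L)$ such that, if $X$ is admissible and $M$ is $L$-stable for $X$, then $\|K(X,M)^{-1}\|\le g$ w.h.p.
\end{prop}

\begin{proof}
Take $w$ from Lemma~\ref{l:bulk}. Split $[n]$ into $J$ classes of size at most $\lceil n/J\rceil$. Group the pairs $e$ according to the classes of their two endpoints. This gives
$$
X=Y_1+\dots+Y_m,\qquad m=J(J+1)/2,
$$
where the $Y_j$ are independent and admissible, and each is supported on at most $3n/J$ vertices. By Lemma~\ref{l:norm}, we can fix $J=J(k,L)$ so that $\|Y_j\|\le w/8$ for all $j$ w.h.p. Put $K_j:=K(Y_1+\dots+Y_j,M)$. Then
$$
K_0=M^{-1},\qquad K_{j+1}=K_j-Y_{j+1}+Q_{Y_{j+1}}(M),
$$
and $\|K_j\|\le C$ w.h.p. We prove the following two claims by induction on $j$.
\begin{itemize}
\item[(I)] There is $g_j=g_j(k,L)$ such that $\|K_j^{-1}\|\le g_j$ w.h.p.
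\item[(II)] $P_0(K_j^{-1}-M)P_0\approx0$ for every deterministic thin projection $P_0$.
\end{itemize}
Both are trivial for $j=0$. Assume that they hold for some $j<m$, and write $Y:=Y_{j+1}$.

\medskip

{\it Removing the small eigenvalues.} The matrix $M$ is $L$-stable for $Y_1+\dots+Y_j$. By Lemma~\ref{l:bulk}, the spectral projection $P_1$ of $K_j$ onto $[-w,w]$ is thin w.h.p. Define
$$
\w M:=\big(K_j(1-P_1)+P_1\big)^{-1},\qquad\Theta:=\w M^{-1}-K_j=P_1(1-K_j)P_1.
$$
Then $\|\w M\|\le1/w$ and $\|\Theta\|\le2$, and $\|\w M^{-1}\|\le C$ w.h.p. Note that the bound on $\|\w M\|$ does not involve $g_j$.

Apply (II) with $P_0=P_{\{y\}}$. The convergence is uniform in $y$. Together with (I), this gives $\frac1n\sum_y\|(K_j^{-1}-M)_{yy}\|\to0$ in probability. The matrix $\w M-K_j^{-1}=P_1(1-K_j^{-1})$ has rank $o(n)$ and bounded norm w.h.p. Therefore
\begin{equation}\label{eq:avg}
\frac1n\sum_y\|(\w M-M)_{yy}\|\to0\quad\text{in probability.}
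\end{equation}

\medskip

{\it Adding the next batch.} Condition on $Y_1,\dots,Y_j$ in an event of probability $1-o(1)$ on which the above bounds hold, and on which the average in \eqref{eq:avg} is $o(1)$. The matrices $\w M$, $\Theta$ and $P_1$ are now deterministic, while the law of $Y$ is unchanged. We apply the preceding lemmas with a larger constant in place of $L$.

By Lemma~\ref{l:rows}(a), we have $Q_Y(M)\approx Q_Y(\w M)$. Hence
\begin{equation}\label{eq:step}
K_{j+1}\approx\w K-\Theta,\qquad\w K:=K(Y,\w M).
\end{equation}
Let $P_0$ be a deterministic thin projection, and let $P$ project onto the sum of the ranges of $P_0$ and $P_1$. Since $\|\w M\|\|Y\|\le1/8$ w.h.p., Lemma~\ref{l:weak} shows that $\|\w K^{-1}\|\le2/w$ w.h.p., and that $P(\w K^{-1}-\w M)P\approx0$.

We now use Lemma~\ref{l:BS} with $T=\w K$ and $T'=\w M^{-1}$. Here $T'-\Theta=K_j$ has smallest singular value at least $1/g_j$. So w.h.p. $\smin(\w K-\Theta)$ is bounded below by a positive constant which depends only on $k$, $L$ and $g_j$. Moreover,
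$$
P(\w K-\Theta)^{-1}P\approx PK_j^{-1}P.
$$
In view of \eqref{eq:step}, this proves (I) and (II) for $j+1$.

\medskip

The number of steps depends only on $k$ and $L$, so we can take $g=g_m$.
\end{proof}

\section{The equation for the outliers}

We first prove a version of Theorem~B in which the stable matrix $M$ is given.

\begin{theorem}\label{th:main}
There is $c=c(k,L)>0$ with the following property. Let $X$ be admissible, let $M$ be $L$-stable for $X$, and put $T:=M^{-1}+\cS(M)$. Fix $\varepsilon>0$. Then w.h.p.
\begin{align*}
\smin(T-X)&\ge c\,\smin(T-Q_X(M))-\varepsilon,\\
\smin(T-Q_X(M))&\ge c\,\smin(T-X)-\varepsilon,
\end{align*}
and, if $\smin(T-Q_X(M))\ge\varepsilon$, the matrices $T-X$ and $T-Q_X(M)$ have the same number of negative eigenvalues.
\end{theorem}

\begin{proof}
For $t\in\C$, put $K(t):=M^{-1}-tX+t^2Q_X(M)$. Recalling that $\Delta=Q_X(M)-\cS(M)$, we have
$$
K(0)-\Delta=T-Q_X(M),\qquad K(1)-\Delta=T-X.
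$$
For $t\in[0,1]$, we have $K(t)=K(tX,M)$, and $M$ is $L$-stable for $tX$. W.h.p., the function $K(t)$ is $C$-Lipschitz on $\{|t|\le2\}$. Applying Proposition~\ref{p:K} at finitely many points, we find a fixed connected complex neighborhood $\Omega$ of $[0,1]$ such that w.h.p.
$$
\sup_{t\in\Omega}\|K(t)^{-1}\|\le2g.
$$

Fix $\delta>0$, and let $P:=P_{\cH_\delta}$. W.h.p., the function $\Phi(t):=P(K(t)^{-1}-M)P$ is holomorphic and bounded by a constant on $\Omega$. It vanishes at zero, and its other Taylor coefficients at zero are $PV_\ell P$. By Proposition~\ref{p:iso}, each of them tends to zero in probability.

By Montel's theorem, a uniformly bounded sequence of holomorphic functions on $\Omega$, whose Taylor coefficients at zero tend to zero, tends to zero uniformly on $[0,1]$. We apply this to the functions $\langle u,\Phi(t)v\rangle$ with arbitrary unit vectors $u,v$, and obtain
$$
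\sup_{t\in[0,1]}\|P(K(t)^{-1}-K(0)^{-1})P\|\to0\quad\text{in probability.}
$$

Since $\Delta$ is block diagonal, $\|\Delta-P\Delta P\|\le\delta$. We apply Lemma~\ref{l:BS} with $\Theta=P\Delta P$. It shows that w.h.p., for all $t,t'\in[0,1]$,
\begin{equation}\label{eq:homotopy}
\smin(K(t)-\Delta)\ge c\,\smin(K(t')-\Delta)-C\delta.
\end{equation}
Here $c$ and $C$ depend only on $k$ and $L$, because the norms of $K(t)^{\pm1}$ and $\Delta$ are bounded independently of $\delta$.

Choose $\delta$ so that $C\delta<\min(1,c)\varepsilon$. The two inequalities of the theorem follow by taking $\{t,t'\}=\{0,1\}$. If $\smin(K(0)-\Delta)\ge\varepsilon$, then \eqref{eq:homotopy} shows that the self-adjoint matrix $K(t)-\Delta$ is invertible for all $t\in[0,1]$. The number of its negative eigenvalues is then constant.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $z\in[-L,L]$ satisfy $\dist(z,\Sigma)\ge1/L$. By Lemma~\ref{l:dyson}, the matrix $M(z)$ is $L'$-stable for some $L'=L'(k,L)\ge L$. By the same lemma and \eqref{eq:off},
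$$
\|M(z)^{-1}+\cS(M(z))-(z-A)\|\le C/\sqrt n.
$$
So Theorem~\ref{th:main} gives the assertions for any deterministic choice of $z=z_n$.

On the set of points $z$ under consideration, $M(z)$ is $L^2$-Lipschitz by the resolvent identity. By \eqref{eq:Qbound}, $H^\sharp(z)$ is $C$-Lipschitz there w.h.p. To obtain the assertions for all $z$ at once, apply them with a smaller $\varepsilon$ on a sufficiently fine net, whose cardinality does not depend on $n$.
\end{proof}

\section{Polynomials in sparse Wigner matrices}

In this section we assume that $np_j\ge c\log n$ for all $j$. A \emph{pencil} is a polynomial $\cL$ of degree at most one whose coefficients are self-adjoint $k\times k$ matrices, for some $k$. The following lemma is a standard form of the linearization trick \cite{HT,An,BMS}.

\begin{lemma}\label{l:lin}
Let $Y^{(n)}$ be tuples of self-adjoint random matrices whose norms are bounded w.h.p., and let $y$ be a tuple of bounded self-adjoint operators. Assume that the following holds for every pencil $\cL$.
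\begin{itemize}
\item If $\cL(y)$ is invertible, then $\smin(\cL(Y^{(n)}))\ge c$ w.h.p. for some $c>0$.
\item Otherwise, $\smin(\cL(Y^{(n)}))\to0$ in probability.
\end{itemize}
Then for every self-adjoint polynomial $F$, the set $\spec F(Y^{(n)})$ converges in probability to $\spec F(y)$ in the Hausdorff distance. Consequently, $\|F(Y^{(n)})\|\to\|F(y)\|$ in probability for every polynomial $F$.
\end{lemma}

\begin{proof}
Fix $z\in\R$. By \cite{An,BMS}, there is a pencil
$$
\cL=\begin{pmatrix}f&u^*\\u&q\end{pmatrix}
$$
such that $q$ has a polynomial inverse and $z-F=f-u^*q^{-1}u$. In the Schur factorization of $\cL$, the triangular factors and their inverses are polynomials. So on bounded tuples, $\smin(\cL)$ is comparable to $\min(1,\smin(z-F))$. The assumed alternative therefore holds for $z-F$, for each $z$. Convergence of the spectra follows by compactness, and the last assertion follows by considering $F^*F$.
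\end{proof}

Let $D$ be a possibly empty tuple of deterministic self-adjoint matrices which converges strongly to $\mathbf d$, and let $s$ be free from $\mathbf d$. For a pencil $\cL$, we write
$$
\cL(W,D)=T_n-X,\quad X=\sum_ja_j\otimes W_j,\qquad\cL(s,\mathbf d)=T_\infty-\cX,\quad\cX=\sum_ja_j\otimes s_j,
$$
where $T_n$ and $T_\infty$ collect the terms which do not involve $W$ or $s$. The matrix $X$ is admissible for some $L$. Since $\E W_j(x,y)^2=(1+o(1))/n$, relation \eqref{eq:off} shows that
\begin{equation}\label{eq:etan}
\eta(B)=\sum_ja_j\,(\id\otimes\tr)(B)\,a_j\otimes1+o(1)\|B\|,
\end{equation}
and the same holds for $\cS(B)$. The operator $\cX$ is semicircular over $\C^{k\times k}\otimes C^*(\mathbf d)$, with covariance $\eta_\infty(B)=\sum_ja_j(\id\otimes\tau)(B)a_j\otimes1$; see \cite{MS}.

\begin{lemma}\label{l:pencil}
In the above setting, the following holds.
\begin{itemize}
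\item[(a)] The normalized traces of polynomials in $(W,D)$ converge in probability to those of $(s,\mathbf d)$. If $\cL(s,\mathbf d)$ is not invertible, then $\smin(\cL(W,D))\to0$ in probability.
\item[(b)] Assume that $\cL(s,\mathbf d)$ is invertible. Put $m:=(\id\otimes\tau)(\cL(s,\mathbf d)^{-1})$ and $\omega:=\sum_ja_jma_j\otimes1$. Then there is $L'$ such that $M_n:=(T_n-\omega)^{-1}$ is $L'$-stable for $X$ for large $n$, and $\|M_n^{-1}+\cS(M_n)-T_n\|\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The moments of $T_n-X_\free$ are sums, over non-crossing pairings, of nested applications of $\eta$. By \eqref{eq:etan}, they converge to the moments of $T_\infty-\cX$. Theorem~\ref{th:moments} with $p=1$ compares the imaginary parts of Stieltjes transforms. It shows that the expected spectral distribution of $T_n-X$ converges to the distribution of $T_\infty-\cX$.

Resampling the blocks $X_{xy}$ with a given $x$ and all $y>x$ is a perturbation of rank at most $2k$. By the bounded differences inequality, the empirical spectral distribution therefore converges in probability. The trace of the free product is faithful, so the support of the limit is $\spec\cL(s,\mathbf d)$. This gives the second assertion. The first one holds because the norms are bounded w.h.p., and moments of pencils determine the traces of all words by polarization.

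(b) Apply Lemma~\ref{l:dyson} to $T_\infty-\cX$. It shows that $T_\infty-\omega$ has an inverse $M_\infty$ with $(\id\otimes\tau)(M_\infty)=m$. It also gives a $k\times k$ matrix $\gamma\ge1$ such that
\begin{equation}\label{eq:gamma}
\eta_\infty\big(M_\infty(\gamma\otimes1)M_\infty\big)=(\gamma-1)\otimes1.
\end{equation}
Strong convergence extends to polynomials with matrix coefficients \cite{Ma}. Hence the spectrum of $T_n-\omega$ converges to that of $T_\infty-\omega$, and $\|M_n\|$ is bounded. Approximating $1/x$ by polynomials near this spectrum and using \eqref{eq:etan}, we get
$$
\cS(M_n)=\omega+o(1),\qquad\eta\big(M_n(\gamma\otimes1)M_n\big)=(\gamma-1)\otimes1+o(1).
$$
The result follows.
\end{proof}

Next, we identify the equation for the outliers of the tuples $s^\alpha$.

\begin{lemma}\label{l:schur}
Let $\cL(x)=a_0\otimes1-\sum_ja_j\otimes x_j$ be a pencil such that $\cL(s)$ is invertible, and let $m:=(\id\otimes\tau)(\cL(s)^{-1})$. Then $\cL(s^\alpha)$ is invertible if and only if
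$$
\varphi(\alpha):=\smin\Big(a_0-\sum_j\alpha_ja_jma_j\Big)>0.
$$
\end{lemma}

\begin{proof}
Split the non-empty words according to their last letter. This identifies the compression of $s^\alpha$ to $e_\emptyset^\perp$ with a direct sum of $r$ copies of $s$, where $e_j$ plays the role of $e_\emptyset$ in the $j$-th copy. The corresponding compression of $\cL(s^\alpha)$ is invertible, and its Schur complement is $a_0-\sum_j\alpha_ja_jma_j$.
\end{proof}

The last ingredient is a routine large deviation estimate. Put $\alpha_j(x):=\sum_yW_j(x,y)^2$ and $\alpha(x):=(\alpha_1(x),\dots,\alpha_r(x))$.

\begin{lemma}\label{l:LD}
Under the assumptions of Theorem~A, the set $\{\alpha(x):x\in[n]\}$ converges in probability to $\cA$ in the Hausdorff distance. Moreover, for $i\ne j$,
$$
\max_x\sum_y|W_i(x,y)W_j(x,y)|\to0\quad\text{in probability.}
$$
\end{lemma}

\begin{proof}
The last assertion follows from \eqref{eq:chernoff}, since each of the sums has expectation $O(\sqrt{p_ip_j})$.

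If $b_j=\infty$, then $\max_x|\alpha_j(x)-1|\to0$ by Lemma~\ref{l:rows}(c). So we may assume that all $b_j$ are finite. Centering changes the norm of a row by $O(\sqrt{p_j})$. We may therefore replace $\alpha_j(x)$ by a sum of $n-1$ independent copies of $\chi_j\xi_j^2/(np_j)$. For such a sum,
$$
\frac1{\log n}\log\E e^{\lambda\alpha_j(x)\log n}\to b_j\big(\E e^{\lambda\xi_j^2/b_j}-1\big),\qquad\lambda\in\R.
$$
By the G\"artner--Ellis theorem \cite{DZ}, $\alpha(x)$ satisfies a large deviation principle with speed $\log n$ and rate $I(\alpha)=\sum_jb_jh_j(\alpha_j)$. The function $I$ is convex, has compact level sets, and vanishes at $(1,\dots,1)$.

Outside an open neighborhood of $\cA$, the infimum of $I$ is greater than $1$. By a union bound, all the points $\alpha(x)$ lie in this neighborhood w.h.p.

Conversely, by convexity, every ball centered in $\cA$ contains a point $\alpha'$ with $I(\alpha')<1-2\kappa$ for some $\kappa\in(0,1/2)$. Consider the vertices $x\le n^{1-\kappa}$. By \eqref{eq:chernoff}, the entries with $y\le n^{1-\kappa}$ contribute $o(1)$ to all their sums simultaneously. The remaining parts of these sums are independent for different $x$, and satisfy the same large deviation principle. For large $n$, each of them falls in a given neighborhood of $\alpha'$ with probability at least $n^{-1+2\kappa}$. So w.h.p. one of them does. It remains to cover $\cA$ by finitely many small balls.
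\end{proof}

\begin{proof}[Proof of Theorem~A]
Let $y:=\bigoplus_{\alpha\in\cA}s^\alpha$. The set $\cA$ is compact, and $\alpha\mapsto s^\alpha$ is norm continuous. Hence the spectrum of a self-adjoint polynomial or a pencil in $y$ is the union of its spectra over $\alpha\in\cA$. We verify the hypothesis of Lemma~\ref{l:lin} for a pencil $\cL(x)=a_0\otimes1-\sum_ja_j\otimes x_j$.

Suppose that $\cL(s)$ is not invertible. Since $(1,\dots,1)\in\cA$, neither is $\cL(y)$. By Lemma~\ref{l:pencil}(a), we have $\smin(\cL(W))\to0$ in probability, as required.

Suppose now that $\cL(s)$ is invertible. We apply Lemma~\ref{l:pencil}(b) with empty $D$. In this case $T_n=a_0\otimes1$ and $M_n=m\otimes1$. By Lemma~\ref{l:LD}, uniformly in $x$,
$$
Q_X(M_n)_{xx}=\sum_{i,j}a_ima_j\sum_yW_i(x,y)W_j(x,y)=\sum_j\alpha_j(x)\,a_jma_j+o(1)
$$
in probability. The matrix $T_n-Q_X(M_n)$ is block diagonal, so the same lemma gives
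$$
\smin(T_n-Q_X(M_n))=\min_x\varphi(\alpha(x))+o(1)\to\min_{\alpha\in\cA}\varphi(\alpha)
$$
in probability. By Theorem~\ref{th:main}, $\smin(\cL(W))$ is bounded below w.h.p. if the limit is positive, and tends to zero otherwise. By Lemma~\ref{l:schur}, the limit is positive exactly when $\cL(y)$ is invertible. This completes the proof.
\end{proof}

\section{Thresholds for strong convergence}

In this section we prove Corollary~C. The next proposition explains why the threshold in part (a) does not depend on the polynomial.

\begin{prop}\label{p:ball}
Assume that $\sum_j(\alpha_j-1)^2\le1$. If $\cL$ is a pencil and $\cL(s)$ is invertible, then $\cL(s^\alpha)$ is invertible.
\end{prop}

\begin{proof}
We use the notation of Lemma~\ref{l:schur}, and put $\beta_j:=\alpha_j-1$ and $N_j:=ma_j$. Since $m^{-1}=a_0-\sum_ja_jma_j$, we have
$$
m\Big(a_0-\sum_j\alpha_ja_jma_j\Big)=1-\sum_j\beta_jN_j^2.
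$$
Relation \eqref{eq:gamma} reads $\sum_jN_j^*\gamma N_j=\gamma-1$. Let $|v|_\gamma:=\langle v,\gamma v\rangle^{1/2}$ and $\rho:=1-1/\|\gamma\|<1$. Then $\sum_j|N_jv|_\gamma^2\le\rho|v|_\gamma^2$ for all $v$. Using this twice, we get
$$
\Big|\sum_j\beta_jN_j^2v\Big|_\gamma\le\Big(\sum_j\beta_j^2\Big)^{1/2}\Big(\sum_{i,j}|N_iN_jv|_\gamma^2\Big)^{1/2}\le\rho|v|_\gamma.
$$
Hence $1-\sum_j\beta_jN_j^2$ is invertible, and Lemma~\ref{l:schur} applies.
\end{proof}

\begin{proof}[Proof of Corollary~C]
All our results hold equally along subsequences of $n$. We may therefore assume that $np_j/\log n\to b_j\in[0,\infty]$ for every $j$.

\medskip

{\it Part (a), sufficiency.} Assume that $b_jh_j(2)\ge1$ for all $j$. Write
$$
h_j(1+\beta)=\sup_\lambda\big(\lambda\beta-\psi_j(\lambda)\big),\qquad\psi_j(\lambda):=\E\big(e^{\lambda\xi_j^2}-1-\lambda\xi_j^2\big)\ge0.
$$
The power series of $\psi_j$ has non-negative coefficients and starts at order two. Hence $\psi_j(\beta\lambda)\le\beta^2\psi_j(\lambda)$ for $\lambda\ge0$ and $|\beta|\le1$. Testing the supremum at $\beta\lambda$, we obtain
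$$
h_j(1+\beta)\ge\beta^2\sup_{\lambda\ge0}\big(\lambda-\psi_j(\lambda)\big)=\beta^2h_j(2),\qquad|\beta|\le1.
$$
For $\beta>1$, convexity gives $h_j(1+\beta)\ge\beta h_j(2)>h_j(2)$. So every $\alpha\in\cA$ lies in $[0,2]^r$, and
$$
\sum_j(\alpha_j-1)^2\le\sum_jb_jh_j(\alpha_j)\le1.
$$
By Proposition~\ref{p:ball}, a pencil is invertible at $s$ if and only if it is invertible at $\bigoplus_{\alpha\in\cA}s^\alpha$. The proof of Theorem~A thus verifies the hypothesis of Lemma~\ref{l:lin} with $y=s$. Together with Lemma~\ref{l:pencil}(a), this gives strong convergence.

\medskip

{\it Part (a), necessity.} Assume that $b_jh_j(2)<1$ for some $j$. If $b_j=0$, the largest row norm of $W_j$ tends to infinity in probability \cite{TY}, and so does $\|W_j\|$.

If $b_j>0$, we apply Theorem~A to $W_j$ alone. The function $h_j$ is continuous on $(0,\infty)$, so $\cA$ contains some $\alpha>2$. The number $z:=\alpha/\sqrt{\alpha-1}>2$ satisfies $m_{sc}(z)=1/\sqrt{\alpha-1}$, and therefore $z=\alpha m_{sc}(z)$. By Lemma~\ref{l:schur}, it belongs to the spectrum of $s_j^\alpha$. Hence $\|W_j\|$ converges to a limit greater than $2=\|s_j\|$.

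\medskip

{\it Part (b), sufficiency.} Assume that $b_j=\infty$ for all $j$, and let $\cL$ be a pencil. If $\cL(s,\mathbf d)$ is not invertible, we use Lemma~\ref{l:pencil}(a). Otherwise, take $M_n$ from Lemma~\ref{l:pencil}(b). The blocks of $X$ are bounded by $o(1/\sqrt{\log n})$, so Lemma~\ref{l:rows}(c) gives
$$
T_n-Q_X(M_n)\approx T_n-\cS(M_n)\approx M_n^{-1}.
$$
By Theorem~\ref{th:main}, $\smin(\cL(W,D))$ is bounded below w.h.p. Lemmas~\ref{l:lin} and~\ref{l:pencil}(a) now yield strong convergence.

\medskip

{\it Part (b), necessity.} Assume that $b_j<\infty$ for some $j$, and choose $\theta\in(0,1)$ with $\theta b_jh_j(2)<1$. Let $D$ be the projection onto the first $\lfloor\theta n\rfloor$ coordinates. It converges strongly to a projection $\mathbf d$ of trace $\theta$. If $s_j$ is free from $\mathbf d$, then $\|\mathbf ds_j\mathbf d\|=2\sqrt\theta$.

On the other hand, the non-zero corner of $DW_jD$ is $(1+o(1))\sqrt\theta$ times a sparse Wigner matrix of size $\lfloor\theta n\rfloor$, for which the constant $b_j$ is replaced by $\theta b_j$. By the necessity argument for part (a), there is $\varepsilon>0$ such that $\|DW_jD\|\ge(2+\varepsilon)\sqrt\theta$ w.h.p. So $(W,D)$ does not converge strongly to $(s,\mathbf d)$.
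\end{proof}

\end{document}
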